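# Decay to N-waves for isentropic gas flow with large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional isentropic Euler equations for arbitrarily large, compactly supported perturbations of a constant state with positive density. Every adiabatic exponent $\gamma>1$ is allowed, and the solution may contain vacuum. First, we complement the relative energy by functionals built from antiderivatives of entropies and obtain a space-time estimate for every bounded entropy solution. Second, we show that each such solution decays in $L^2$ at the optimal rate $t^{-1/4}$ and approaches a sum of two N-waves at a faster algebraic rate.

## 1. Introduction

A localized disturbance of a gas at rest is expected to split into two sound pulses. Each pulse loses energy in shocks and finally takes the shape of the letter N. We prove this, with no restriction on the size of the disturbance, for the isentropic Euler equations
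$$\partial_t\rho+\partial_xm=0,\qquad \partial_tm+\partial_x\Big(\frac{m^2}{\rho}+p(\rho)\Big)=0,\qquad x\in\mathbb R,\ t>0, \tag{1.1}$$
with density $\rho$, momentum $m$ and pressure proportional to $\rho^\gamma$, $\gamma>1$.

Earlier work follows two approaches. The first uses characteristics and wave interactions. Lax [15] proved convergence to N-waves for convex scalar laws. Glimm and Lax [12] proved decay for $2\times2$ systems with data of small oscillation. DiPerna [8] and Liu [18] obtained N-wave asymptotics for systems in the framework of small total variation. Decay for large data of bounded variation is known for the isothermal gas [1]. For $\gamma>1$ and general large data, the bounds on the total variation that these methods need are not available.

The second approach works with the bounded entropy solutions given by compensated compactness [7, 9, 16, 17]. Chen and Frid [3, 4] studied decay of periodic solutions and convergence along rays, by compactness arguments that give no rate. Tsuge [21] addresses the open problem of decay for large data and obtains an attracting region for solutions constructed by a difference scheme. Closest to our result is the dispersive estimate of Talamini [20] for vanishing viscosity solutions of genuinely nonlinear $2\times2$ systems. It assumes strict hyperbolicity, which fails for (1.1) at vacuum. To our knowledge, neither the sharp rate nor the asymptotic profile has been obtained for (1.1) with large data.

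Our starting point is an idea that Giesselmann, Gugat and Kunkel [11], following [10], use to synchronize observers for pipe flow. In their setting the relative energy yields decrease only in the measured variable. They recover the other variable from an additional functional, the integral of an antiderivative of one error component against the other component. In (1.1) there is neither friction nor nudging, and energy is lost only through a measure of unknown structure. We show that functionals of the same form, with suitable entropies in place of the state variables, convert this loss into control of the whole state.

The paper has two main results. The first is a space-time $L^6$ estimate, Theorem 3.4. The second, Theorem 4.1, states that
$$\|U(t)-\bar U\|_{L^2}\le Ct^{-1/4},\qquad \|U(t)-\bar U-\text{two N-waves}\|_{L^2}\le Ct^{-1/4-\sigma}$$
with some $\sigma>0$, where $U=(\rho,m)$ and $\bar U$ is the state at infinity.

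Several tools come from elsewhere. The formula for the derivative of our functionals is Varadhan's interaction identity, used for conservation laws in [13]. Entropies with data on characteristic lines are classical, see [19]. The passage from one entropy inequality to a Hamilton–Jacobi equation through a quartic expression is due to De Lellis, Otto and Westdickenberg [6], and was made quantitative in [5, 14]. Fractional variations were applied to scalar laws in [2]; we apply them to the antiderivative.

Section 2 fixes the setting. Section 3 constructs the entropies and functionals. Section 4 compares each wave family with Burgers' equation and proves the convergence.

## 2. General setup and weak entropies

Set
$$\theta=\frac{\gamma-1}2,\qquad \kappa=\frac{\gamma+1}4,\qquad \lambda=\frac{3-\gamma}{2(\gamma-1)}>-\frac12 .$$
After a Galilean transformation and a change of units, $p(\rho)=\theta^2\rho^\gamma/\gamma$ and $\bar U=(1,0)$. We write $c=\rho^\theta$ and $u=m/\rho$, with $u=0$ at vacuum. Let $d\omega=C_\lambda(1-s^2)^\lambda ds$ be normalized to a probability measure on $(-1,1)$. The weak entropy pair generated by $\psi\in C^2(\mathbb R)$ is, see [17],
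$$\eta_\psi=\rho\int\psi(u+cs)\,d\omega(s),\qquad q_\psi=\rho\int(u+\theta cs)\,\psi(u+cs)\,d\omega(s). \tag{2.1}$$
We make the following assumptions, with arbitrary $R\ge2$ and $L>0$.

**(A1) Bounded entropy solution.** $U$ is weakly continuous in $t\ge 0$ and takes values in $K=\{0\le\rho\le R,\ |m|\le R\rho\}$. For every convex $\psi\in C^2$ it satisfies $\partial_t\eta_\psi(U)+\partial_xq_\psi(U)\le0$ in distributions on $[0,\infty)\times\mathbb R$, with initial value $\eta_\psi(U_0)$.

**(A2) Localized perturbation.** $U_0(x)=\bar U$ for $|x|>L$.

The choices $\psi=\pm1,\pm\xi$ give (1.1). For all $\gamma>1$ and all data with $\rho_0\ge0$ and $\rho_0,u_0$ bounded, a solution satisfying (A1) for some $R$ exists [7, 9, 16, 17]. Constants $C$ and symbols $O(\cdot)$ depend only on $\gamma,R,L$ and on entropies that have been fixed.

We call $(\eta,q)=(\eta_\psi-\eta_\psi(\bar U),\,q_\psi-q_\psi(\bar U))$ an *admissible pair*. Such pairs are continuous on $K$. Examples are $(\rho-1,m)$, the momentum pair $\mathbf m=(m,\ \rho u^2+p-p(1))$, and the relative energy pair $\mathbf e=(e,q_e)$, where
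$$e=\tfrac12\rho u^2+H,\qquad H=\frac{p-p(1)-\theta^2(\rho-1)}{\gamma-1},\qquad q_e=u\,(e+p-p(1)).$$

We use the Riemann invariants $a=u+c-1$, $b=-u+c-1$ and put $r=\max(|a|,|b|)$. Away from vacuum, every pair satisfies
$$q_a=\Lambda_+\eta_a,\quad q_b=\Lambda_-\eta_b,\qquad \Lambda_\pm=u\pm\theta c,\qquad \partial_a\Lambda_+=-\partial_b\Lambda_-=\kappa. \tag{2.2}$$
Let $v_\pm=m\pm\theta(\rho-1)$ and $v=v_+$. Taylor expansion and compactness give, on $K$,
$$\begin{gathered}e=\tfrac14(a^2+b^2)+O(r^3),\qquad q_e-\theta e=-\tfrac\theta2b^2+O(r^3),\qquad C^{-1}r^2\le e\le Cr^2,\\ v_+=a+O(r^2),\qquad v_-=-b+O(r^2),\qquad r\le C(|v|+|b|).\end{gathered} \tag{2.3}$$
For the last bound, note that on $b=0$ the function $v=\rho(c-1)+\theta(\rho-1)$ vanishes only at $\rho=1$. Moreover,
$$\partial_tv+\partial_x(\theta v+F)=0,\qquad 0\le F:=\rho u^2+(\gamma-1)H=\tfrac\kappa2v^2+O(r|b|+r^3). \tag{2.4}$$

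Let $\mu=-\partial_te-\partial_xq_e\ge0$. Since $|q_e|\le Ce$, integration over cones shows that $U=\bar U$ for $|x|>L+Ct$. Let $E(t)\le C$ be the nonincreasing, right-continuous representative of $\int e\,dx$. By convexity, $\int e(U(t))\,dx\le E(t)$ for every $t$. For $\psi\in C^2$, the functions $C\xi^2\pm\psi$ are convex on the bounded range of $u+cs$. Hence every admissible pair satisfies
$$|\partial_t\eta+\partial_xq|\le C\mu,\qquad\text{where}\quad \mu((t,\infty)\times\mathbb R)\le E(t). \tag{2.5}$$

The reflection $(x,u)\mapsto(-x,-u)$ preserves (A1) and (A2) and exchanges $a$ and $b$. It acts on pairs by $(\eta,q)(a,b)\mapsto(\eta,-q)(b,a)$.

## 3. Construction of additional functionals

For admissible pairs $\mathbf f_i=(\eta_i,q_i)$ we define a functional and a *bracket* by
$$\mathcal F(t)=\int_{\mathbb R}\Big(\int_{-\infty}^x\eta_1\,dx'\Big)\eta_2\,dx,\qquad [\mathbf f_1,\mathbf f_2]=\eta_1q_2-\eta_2q_1 . \tag{3.1}$$
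Up to entropy production, $\mathcal F'$ is the integral of the bracket. We call a pair *quadratic* if $\eta=O(r^2)$. We look for a combination of brackets of quadratic pairs that is positive on $K\setminus\{\bar U\}$.

### 3.1. Entropies in Riemann invariants

Let $I_0=[-\frac12,\frac12]$ and $\mathcal C=\{f\in C^\infty(I_0):f(0)=0\}$, with norm $\|f'\|_{L^2}$. Fix a smooth even function $\zeta$, nonincreasing on $[0,\infty)$, with $\zeta=1$ on $[-1,1]$ and support in $[-2,2]$. Put $\zeta_\delta=\zeta(\cdot/\delta)$.

**Lemma 3.1.** *There are $r_0>0$ and a linear map $f\mapsto A^f=(\eta,q)$ from $\mathcal C$ to admissible pairs, smooth away from vacuum, such that*
$$\eta(a,0)=f(a),\quad \eta(0,b)=0\quad\text{for }|a|,|b|\le r_0,\qquad \max_K|A^f|\le C\|f'\|_{L^2}.$$

*Proof.* For $\rho>0$, formula (2.1) reads $\eta_\psi=\int\chi\psi\,d\xi$ with
$$\chi=C_\lambda(1+a-\xi)_+^\lambda(1+b+\xi)_+^\lambda .$$
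Let $r_0\le\frac18$ and $g=\zeta_{r_0}f$. With constants independent of $r_0$, we have $\|g'\|_2\le C\|f'\|_2$ and $\|g\|_2\le Cr_0\|f'\|_2$. Therefore $\|\hat g\|_1\le Cr_0^{1/2}\|f'\|_2$.

Let $\phi$ be the Riemann–Liouville derivative of $g$ of order $\lambda+1$, normalized so that $x_+^\lambda*\phi=g$. It is smooth, vanishes for $x\le-2r_0$, and satisfies $|\hat\phi(k)|=C|k|^{\lambda+1}|\hat g(k)|$. Fix $\chi_0\in C_c^\infty(0,2)$ equal to $C_\lambda^{-1}(1+\xi)^{-\lambda}$ on $[\frac12,\frac32]$, and set $\psi_f(\xi)=\chi_0(\xi)\phi(\xi-1)$. For $a,b\in I_0$ we obtain $\eta_{\psi_f}(a,0)=g(a)$ and
$$\eta_{\psi_f}(0,b)=C_\lambda\int(-x)_+^\lambda(2+x+b)^\lambda\chi_0(1+x)\,\phi(x)\,dx=:(\mathcal Lf)(b).$$
The kernel multiplying $\phi$, and each of its $b$-derivatives, has Fourier transform $O((1+|k|)^{-\lambda-1})$. So each derivative of $\mathcal Lf$ is bounded by a multiple of $\|\hat g\|_1$. Also $\mathcal Lf(0)=g(0)=0$. For small $r_0$, the operator $\mathcal L$ thus maps the completion of $\mathcal C$ into $\mathcal C$ with norm at most $\frac12$.

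Put $f_1=(1-\mathcal L^2)^{-1}f$ and $f_2=-\mathcal Lf_1$. Both belong to $\mathcal C$. The entropy generated by $\psi(\xi)=\psi_{f_1}(\xi)+\psi_{f_2}(-\xi)$ has the traces $f_1+\mathcal Lf_2=f$ and $\mathcal Lf_1+f_2=0$ on $[-r_0,r_0]$.

It remains to prove the bound on $K$. The decay of Bessel functions gives $|\hat\chi(k)|\le C\rho(1+c|k|)^{-\lambda-1}$. Since $\rho=c^{2\lambda+1}$ and $2\lambda>-1$,
$$\|\chi\|_{H^\lambda}^2\le C\rho\int(c+|k|)^{2\lambda}(1+|k|)^{-2\lambda-2}dk\le C.$$
The $H^{-\lambda}$ norms of $\psi$ and $\xi\psi$ are at most $C\|f'\|_2$. Duality and the identity $q_\psi=\theta\eta_{\xi\psi}+(1-\theta)u\eta_\psi$ finish the proof. ∎

We write $B^f$ for the reflection of $A^f$, and $A_i,B_i$ when $f(a)=a^i$. To a pair we associate $Y=\Lambda_+\eta-q$, so that
$$[\mathbf f_1,\mathbf f_2]=\eta_2Y_1-\eta_1Y_2. \tag{3.2}$$
Let $\|f\|_a$ be the maximum of $|f|$ between $0$ and $a$.

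**Lemma 3.2.** *After decreasing $r_0$, every smooth admissible pair with the traces $f$ and $0$ of Lemma 3.1 satisfies, for $r\le r_0$,*
$$\eta=f(a)+O(r\|f\|_a),\qquad Y=\kappa\int_0^af+O(r|a|\,\|f\|_a),$$
*with constants independent of $f$. In particular, a smooth admissible pair with traces $f$ and $g$ equals $A^f+B^g$ for $r\le r_0$.*

*Proof.* Let $X=q-\Lambda_-\eta$. By (2.2), $X_b=Y_a=\kappa\eta$, $X+Y=2\theta c\eta$ and $Y(0,b)=0$. Hence $Y=\kappa\int_0^a\eta(s,b)\,ds$ and
$$2\theta c\,\eta(a,b)=2\theta c(a,0)f(a)+\kappa\int_0^a(\eta(s,b)-f(s))\,ds+\kappa\int_0^b\eta(a,s)\,ds.$$
Take the maximum over the rectangle with corners $0$ and $(a,b)$ and absorb the integrals. This gives $|\eta|\le C\|f\|_a$ on the rectangle. Inserting this bound into the two formulas proves the estimates. The last assertion follows from the case of zero traces. ∎

### 3.2. Control of large deviations

**Lemma 3.3.** *For every $r_1>0$ there is a linear combination $\mathcal P$ of brackets of quadratic pairs such that $\mathcal P\ge0$ on $K$ and $\mathcal P>0$ where $r\ge r_1$.*

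*Proof.* We may assume that $r_1$ is small. Let $\mathcal T=\{a\le0,\ b\le0\}$. This is a compact subset of $K$ containing the vacuum.

*Step 1: $[\mathbf m,\mathbf e]>0$ on $\mathcal T\setminus\{\bar U\}$.* Direct computation gives
$$[\mathbf m,\mathbf e]=(p(1)-p)\big(H-\tfrac12\rho u^2\big).$$
At vacuum this equals $p(1)^2$. At the other points of $\mathcal T\setminus\{\bar U\}$ we have $0<\rho<1$ and $|u|\le1-c$. For $0<s<1$, one has $p(1)-p(s)=\int_s^1\theta^2z^{2\theta}dz>\theta s^{\theta+1}(1-s^\theta)$. Therefore
$$\frac H\rho=\int_\rho^1\frac{p(1)-p(s)}{s^2}\,ds>\tfrac12(1-c)^2\ge\tfrac12u^2 .$$

*Step 2: modification near $\bar U$.* Let $f_*(a)=e(a,0)=\frac14a^2(1+O(a))$ and $g_\varepsilon(a)=\frac12a\zeta_\varepsilon(a)$. Define
$$\mathbf e_\delta=\mathbf e-A^{\zeta_\delta f_*}-B^{\zeta_\delta f_*},\qquad \mathbf m_\varepsilon=\mathbf m-A^{g_\varepsilon}+B^{g_\varepsilon}.$$
Both pairs are quadratic. By Lemma 3.1 they converge uniformly on $K$ to $\mathbf e$ and $\mathbf m$ as $\delta,\varepsilon\to0$. Fix $\delta$ so small that $[\mathbf m,\mathbf e_\delta]>0$ on $\mathcal T\cap\{r\ge r_1\}$.

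For $r\le r_1$ we have $\mathbf e_\delta=A^f+B^f$ with $f=(1-\zeta_\delta)f_*$. The pair $A^f$ vanishes there if $|a|\le\delta$. If $a<0$, the monotonicity of $\zeta$ gives $\|f\|_a=f(a)$ and $\int_a^0f\le(\frac13+Cr)|a|f(a)$.

For the momentum pair, $m=\frac12(a-b)(1+O(r))$, $Y_a=\kappa m$ and $Y_b=-\theta+O(r)$. Hence
$$Y_{\mathbf m}=\tfrac\kappa4a^2-\theta b+O\big(r(a^2+|b|)\big).$$
By (3.2) and Lemma 3.2, for $a<0$ and $r\le r_1$,
$$[\mathbf m,A^f]\ge f(a)\Big(\tfrac\kappa4a^2-\theta b-\tfrac\kappa6a^2-Cr(a^2+|b|)\Big)\ge f(a)\Big(\tfrac\kappa{24}a^2-2\theta b_+\Big).$$
The smallness of $r_1$ used here does not depend on $\delta$. By reflection, $[\mathbf m,B^f](a,b)=[\mathbf m,A^f](b,a)$. Thus, for a large constant $C$,
$$[\mathbf m,\mathbf e_\delta]\ge C^{-1}\delta^2|\mathbf e_\delta|\qquad\text{on }\{r\le r_1,\ a,b\le C^{-1}\delta^2\}.$$
For small $\varepsilon$, the bracket $\mathcal P_{\rm in}=[\mathbf m_\varepsilon,\mathbf e_\delta]$ is therefore nonnegative on this set and positive on $\mathcal T\cap\{r\ge r_1\}$. In particular it is nonnegative on a neighborhood of $\mathcal T$ in $K$.

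*Step 3: states outside $\mathcal T$.* The functions $\psi_1=(\xi-1)_+^3$ and $\psi_2=(\xi-1)\psi_1$ generate quadratic pairs. By (2.1) and symmetrization, their bracket is
$$\tfrac12\theta\rho^2c^2\iint(s-s')^2\,\psi_1(u+cs)\,\psi_1(u+cs')\,d\omega(s)\,d\omega(s').$$
It is nonnegative, and it is positive if $\rho>0$ and $a>0$. Adding its mirror image gives a combination $\mathcal P_{\rm out}\ge0$ that is positive on $K\setminus\mathcal T$.

The closure of $\{\mathcal P_{\rm in}<0\}\cup\{\mathcal P_{\rm in}\le0,\ r\ge r_1\}$ is compact and disjoint from $\mathcal T$. So $\mathcal P=\mathcal P_{\rm in}+C\mathcal P_{\rm out}$ has the required properties for large $C$. ∎

**Theorem 3.4.** *Under (A1) and (A2), for every $T\geq 0$,*
$$\int_T^\infty\!\!\int_{\mathbb R}(r^6+a^2b^2)\,dx\,dt\le CE(T)^2. \tag{3.3}$$

*Proof.* By (3.2) and Lemma 3.2, near $\bar U$ we have, up to factors $1+O(r)$,
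$$[A_2,A_3]=\tfrac\kappa{12}a^6,\qquad [B_3,B_2]=\tfrac\kappa{12}b^6,\qquad [B_2,A_2]=2\theta a^2b^2 .$$
The sum of these brackets and a large multiple of $\mathcal P$, with $r_1$ small, is at least $C^{-1}(r^6+a^2b^2)$ on $K$.

Now take any two quadratic pairs and put $\mu_i=-\partial_t\eta_i-\partial_xq_i$. After mollification of $\eta_i,q_i,\mu_i$ in $(t,x)$, the functional (3.1) satisfies
$$\mathcal F'=\int[\mathbf f_1,\mathbf f_2]\,dx-\int\Big(\int_{-\infty}^x\mu_1\Big)\eta_2\,dx-\int\Big(\int_{-\infty}^x\eta_1\Big)\mu_2\,dx .$$
After time $T$ we have $\|\eta_i\|_{L^1}\le CE(T)$. Integrate, use (2.5) and remove the mollification. This gives $\big|\int_s^t\!\int[\mathbf f_1,\mathbf f_2]\big|\le CE(T)^2$ for $T<s<t$. Summing over the brackets above proves (3.3). ∎

### 3.3. An entropy inequality for one wave family

The energy inequality concerns the sum $a^2+b^2$. The next lemma gives an inequality for one family alone, with a small defect.

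**Lemma 3.5.** *Let $n=\lambda+3$, let $\varepsilon>0$ be small and put $\Gamma=\varepsilon^{-n}$. There is an admissible pair $(w,\theta w+j)$ such that*
$$\partial_tw+\partial_x(\theta w+j)\le C\varepsilon\mu, \tag{3.4}$$
$$|w-v^2|\le C\Gamma(|v|r^2+r^4),\qquad |j-\tfrac23\kappa v^3|\le C\Gamma(v^2|b|+r^4)\qquad\text{on }K. \tag{3.5}$$
*For $|k|\le1$ put*
$$W=w-2kv+k^2,\qquad J=j-2kF+\tfrac\kappa3k^3,\qquad Z=r^6+a^2b^2+k^2b^2+k^6 .$$
*Then*
$$(\tfrac\kappa2k^2-F)W+(v-k)J\ge\tfrac\kappa{12}(v-k)^4-C\Gamma^2\big(Z+k^2\sqrt Z\big). \tag{3.6}$$
*The constants do not depend on $\varepsilon$.*

*Proof.* Choose a smooth $\Psi$ that vanishes on $(-\infty,-1]$, with $0\le\Psi''\in C_c^\infty(-1,0)$ and $\Psi''\not\equiv0$. For the convex function $\psi(\xi)=\Psi((\xi-1)/\varepsilon)$,
$$\eta_\psi=\rho\int\psi\Big(s+\frac{1+s}2a-\frac{1-s}2b\Big)d\omega(s).$$
At $a=b=0$ only the range $1-s<\varepsilon$ contributes. At that point, therefore, $\partial_b^i\eta_\psi=O(\varepsilon^{\lambda+1})$ for $i\le3$, $\partial_a\eta_\psi=O(\varepsilon^\lambda)$, and $\partial_a^2\eta_\psi$ is positive and comparable to $\varepsilon^{\lambda-1}$.

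Subtract the affine part of $\eta_\psi$ in $(\rho,m)$ at $\bar U$, together with its flux. Then divide by half the resulting second $a$-derivative. The new pair satisfies $\partial_t\eta+\partial_xq\le0$ and is $O(\Gamma)$ on $K$. Its traces are
$$a^2+O(\Gamma|a|^3),\qquad \varepsilon_2b^2+\varepsilon_3b^3+O(\Gamma b^4),\qquad\text{with }\varepsilon_2,\varepsilon_3=O(\varepsilon).$$
We define $(w,\theta w+j)$ by subtracting $\varepsilon_2B_2+\varepsilon_3B_3$. Then (3.4) follows from (2.5). For $r\le r_0$, Lemma 3.2 and $j=(\Lambda_+-\theta)w-Y$ give
$$w=a^2+O(\Gamma(a^2r+b^4)),\qquad j=\tfrac23\kappa a^3+O(\Gamma(a^2|b|+r^4)).$$
Since $a=v+O(r^2)$, this implies (3.5). For $r\ge r_0$, (3.5) follows from the bound on $K$.

If $F,w,j$ are replaced by $\frac\kappa2v^2,\ v^2,\ \frac23\kappa v^3$, the left side of (3.6) equals $\frac\kappa6(v-k)^4$. Put $z=|v|+|k|$, so that $r\le C(z+|b|)$ and $z^2b^2+z^6+b^6\le CZ$. By (2.4) and (3.5), the error of this replacement is at most
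$$C\Gamma\big(z^3|b|+z^5+z^2b^2+zb^4+b^6\big)\le C\Gamma\big(z^2\sqrt Z+Z\big).$$
Now use $z^2\le C((v-k)^2+k^2)$ and Young's inequality. ∎

## 4. Convergence to N-waves

For $P,Q\ge0$ the N-wave is
$$N_{P,Q}(t,y)=\begin{cases}y/(\kappa t),&-\sqrt{2\kappa Pt}<y<\sqrt{2\kappa Qt},\\0,&\text{otherwise.}\end{cases}$$
Its $L^2$ norm is a constant multiple of $t^{-1/4}$.

**Theorem 4.1.** *Let $\gamma>1$ and let $U$ satisfy (A1) and (A2). There are $\sigma=\sigma(\gamma)>0$, $C=C(\gamma,R,L)$ and numbers $P_\pm,Q_\pm\ge0$ with*
$$Q_\pm-P_\pm=\int_{\mathbb R}\big(m_0\pm\theta(\rho_0-1)\big)dx$$
*such that, for all $t\ge1$,*
$$\|U(t)-\bar U\|_{L^2(\mathbb R)}\le Ct^{-1/4}, \tag{4.1}$$
$$\big\|m(t)\pm\theta(\rho(t)-1)-N_{P_\pm,Q_\pm}(t,\cdot\mp\theta t)\big\|_{L^2(\mathbb R)}\le Ct^{-1/4-\sigma}. \tag{4.2}$$

**Remark 4.2.** If the excess mass or the total momentum is nonzero, at least one N-wave is nontrivial. Then $t^{1/4}\|U(t)-\bar U\|_{L^2}$ has a positive limit, so the rate in (4.1) is optimal. Our value of $\sigma$ is not optimized. We do not prove the convergence in $L^1$ that is known for small data.

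### 4.1. General strategy of the proof of Theorem 4.1

By reflection it suffices to study the right-moving family. We use the coordinate $y=x-\theta t$ and the antiderivative $h(t,y)=\int_{-\infty}^yv$. By (2.4), $h$ is Lipschitz and
$$h_y=v,\qquad h_t=-F\le0 .$$
On successive time intervals we compare $h$ with the Hopf–Lax semigroup
$$S_\tau f(y)=\min_{y'}\Big(f(y')+\frac{(y-y')^2}{2\kappa\tau}\Big).$$
Errors are measured in the $\frac32$-variation
$$\|f\|_{*,I}=\sup\Big(\sum_i|f(y_{i+1})-f(y_i)|^{3/2}\Big)^{2/3},$$
where the supremum runs over finite increasing sequences in the interval $I$. We omit $I$ if $I=\mathbb R$. This seminorm is contracted by $S_\tau$, and it controls $\tau^{1/2}$ times the energy.

Let $f,g$ be Lipschitz with compactly supported derivatives, and let $G=S_\tau f$. We use the classical facts
$$G_\tau=-\tfrac\kappa2G_y^2,\qquad G_{yy}\le\frac1{\kappa\tau},\qquad \|G_y\|_2\le\|f'\|_2,\qquad \min G=\min f .$$
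Minimizers $y'$ are nondecreasing in $y$. Comparison with the choice $y'=y$ shows that
$$|y-y'|\le(2\kappa\tau\|f'\|_2)^{2/3}. \tag{4.3}$$

**Lemma 4.3.** *For such $f,g,G$ and every interval $I$:*

(i) $\|f\|_{*,I}^{3/2}\le C\int_I|f|^{1/2}|f'|\,dy$.

(ii) $\|S_\tau f-S_\tau g\|_*\le\|f-g\|_*$.

(iii) $\int_IG_y^2\,dy\le C\tau^{-1/2}\|G\|_{*,I'}^{3/2}$, *where $I'$ is $I$ enlarged on both sides by $(2\kappa\tau\operatorname{osc}f)^{1/2}$.*

*Proof.* (i) Apply $|x-x'|^{3/2}\le C\big|\,|x|^{1/2}x-|x'|^{1/2}x'\big|$ to consecutive values of $f$.

(ii) For fixed $y$, the function $\vartheta\mapsto S_\tau(g+\vartheta(f-g))(y)$ is concave. Its derivative is almost everywhere $(f-g)(y'_\vartheta(y))$, where $y'_\vartheta(y)$ is a minimizer. Since $y'_\vartheta$ is nondecreasing, integration in $\vartheta$ and Minkowski's inequality give the claim.

(iii) If $G_y(y)=z>0$, the bound on $G_{yy}$ shows that $G$ increases strictly on $[y-\kappa\tau z,y]$, by at least $\kappa\tau z^2/2$. In particular $\kappa\tau z\le(2\kappa\tau\operatorname{osc}f)^{1/2}$. The case $z<0$ is symmetric. Consider a maximal subinterval of $I'$ on which $G$ is strictly monotone, with increment of modulus $d$. On its intersection with $I$ we have $|G_y|\le(2d/\kappa\tau)^{1/2}$, so it contributes at most $C\tau^{-1/2}d^{3/2}$. Sum over these subintervals. ∎

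### 4.2. Separation of the two families

For large $T$ define
$$\Theta(T)=1+\sup_{t\le T}t^{1/2}E(t),\qquad \mathcal E=T^{-1/2}\Theta(T),\qquad \beta=\frac1{8n+12},\qquad D=T^{1-\beta}.$$
Then $E(T)\le\mathcal E\le C$, and $\mathcal E$ is nonincreasing in $T$. By (3.3) and Hölder's inequality, for $s\le T$,
$$\int_s^{16T}\!\!\int r^3\le C\,(TE(s))^{3/4}E(s)^{1/2}\le CT^{3/4}E(s). \tag{4.4}$$

**Lemma 4.4.** *For large $T$,*
$$\int_T^{16T}\Big(\int_{|y|\le2D}b^2\,dy+\int_{|y|\ge D/4}v^2\,dy\Big)dt\le CT^{1-\beta}\mathcal E .$$

*Proof.* Test the energy inequality with $\min\{(y+2D)_+,4D\}$. By (2.3) and (4.4), the first integral is at most $C(D+T^{3/4})E(T)$.

For the second, take a cutoff $0\le\chi\le1$ that vanishes for $|y|\le D/8$, equals $1$ for $|y|\ge D/4$, and has $|\chi'|\le C/D$. By finite speed of propagation, $U=\bar U$ on its support up to a time $s=D/C$. We have $E(s)\le CT^{\beta/2}\mathcal E$.

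Test (3.4) with $\chi$, taking $\varepsilon=T^{-2\beta}$. Since $|j|\le C\Gamma r^3$, we obtain for almost every $t\in[T,16T]$
$$\int\chi w\,dy\le C\big(\varepsilon+\Gamma T^{\beta-1/4}\big)E(s)\le CT^{-\beta}\mathcal E .$$
Here we used $\Gamma T^{\beta-1/4}=\varepsilon$, which holds by the choice of $\beta$. Integrate in time, and use $|w-v^2|\le C\Gamma r^3$ and (4.4). ∎

### 4.3. Comparison with Burgers' equation

**Lemma 4.5.** *Let $\sigma_1=\beta/(48n+60)$. If $T$ is large, $T\le s$ and $s+T\le t\le16T$, then*
$$\int_{-D}^D|h(t)-S_{t-s}h(s)|\,dy\le CT^{1-\sigma_1}\mathcal E .$$

*Proof.* Put $\delta=T^{-3\sigma_1}$ and use Lemma 3.5 with $\varepsilon=\delta^4$. Then
$$\Gamma^2\delta^{-6}T^{-\beta/2}=\delta^4. \tag{4.5}$$

*Step 1: a local length scale.* Define a measure on the $y$-axis by
$$\begin{aligned}\mathfrak m(I)={}&\int_I\big(v(s)^2+v(t)^2\big)+\mu((s,t)\times I)+\frac1{\delta T}\int_{t-3\delta T}^t\int_Ir^2\\ &+\int_s^t\!\!\int_I\Big(\frac{r^2}T+\frac{r^6+a^2b^2}{\mathcal E}\Big)+T^{\beta-1}\int_{I\cap[-2D,2D]}\Big(\mathcal E+\int_s^tb^2\,d\tau\Big)dy .\end{aligned}$$
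Theorem 3.4 and Lemma 4.4 give $\mathfrak m(\mathbb R)\le C\mathcal E$.

Let $\nu\in(0,1)$ be a constant, fixed in Step 2. For $|y_0|\le D$, let $\ell(y_0)$ be the largest $l$ with $\mathfrak m([y_0-l,y_0+l])\ge\nu l^3/T^2$. The last term of $\mathfrak m$ and the bound on its total mass give
$$T^{1+\beta}\mathcal E\le\ell(y_0)^2,\qquad \ell(y_0)\le CT^{2/3}\le D/2. \tag{4.6}$$
We shall prove
$$|h(t,y_0)-S_{t-s}h(s)(y_0)|\le C\delta^{1/3}\,\ell(y_0)^2/T. \tag{4.7}$$

This implies the lemma. Indeed, Vitali's lemma gives disjoint intervals $[y_i-\ell(y_i),y_i+\ell(y_i)]$ such that each $y_0$ satisfies $|y_0-y_i|\le5\ell(y_i)$ and $\ell(y_0)\le2\ell(y_i)$ for some $i$. The integral in the lemma is then at most
$$C\delta^{1/3}T^{-1}\sum_i\ell(y_i)^3\le C\delta^{1/3}\,T\,\mathfrak m(\mathbb R).$$

*Step 2: rescaling.* Fix $y_0$ and write $\ell=\ell(y_0)$ and $\alpha=\ell/T$. By (4.6), $\mathcal E/(T\alpha^2)\le T^{-\beta}$ and $\alpha\le CT^{-1/3}$.

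Measure time in units of $T$ and $y-y_0$ in units of $\ell$. Divide $v,k$ by $\alpha$; $F,w,W$ by $\alpha^2$; $j,J$ by $\alpha^3$; and $Z$ by $\alpha^4$. Divide $h-h(s,y_0)$ by $\alpha\ell$, and the measure $\mu$ by $\alpha^2\ell$. We keep the same letters. The relations $h_y=v$, $h_\tau=-F$ and $w_\tau+j_y\le C\varepsilon\mu$ keep their form, as do (3.6) and the formula for $S_\tau$. Now $1\le t-s\le16$.

By the maximality of $\ell$, for every $l\ge1$,
$$\int_{-l}^l\big(v(s)^2+v(t)^2\big)+\int_s^t\!\!\int_{-l}^lF\le C\nu l^3, \tag{4.8}$$
with $C$ independent of $\nu$. On $[-l,l]$, this bounds the oscillations of $h(s)$ and $h(t)$, and the mean of $h(s)-h(t)$, by $C\sqrt\nu\,l^2$. Also $h(s,0)=0$ and $h(t)\le h(\tau)\le h(s)$. So we can fix $\nu$ such that
$$|h(\tau,y)|\le\frac{\max(1,y^2)}{64\kappa}\qquad\text{for }s\le\tau\le t. \tag{4.9}$$

Let $\Omega=(s,t)\times(-2,2)$. The other terms of $\mathfrak m$, together with (2.4), (3.5) and the Cauchy–Schwarz inequality, give
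$$\mu(\Omega)\le C,\qquad\int_{t-3\delta}^t\int_{-2}^2F\le C\delta,\qquad \iint_\Omega\Big(|F-\tfrac\kappa2v^2|+\frac{|w-v^2|}\Gamma\Big)\le CT^{-\beta/2}. \tag{4.10}$$
They also show that, on any subset of $\Omega$ where $|k|\le1/(\kappa\delta)$,
$$\iint Z\le C\delta^{-6}T^{-\beta}. \tag{4.11}$$
On such a set the unscaled slope $\alpha k$ has modulus at most $1$, so (3.6) applies.

Let $h_*=S_{t-s}h(s)(0)\le0$. We have to show that $|h(t,0)-h_*|\le C\delta^{1/3}$.

*Step 3: upper bound.* By (4.9), a minimizer $y'$ defining $h_*$ lies in $[-1,1]$. Let $\kappa k$ be the speed of the segment from $(s,y')$ to $(t,0)$. Then
$$h_\tau+\kappa kh_y\le\tfrac\kappa2k^2+|F-\tfrac\kappa2v^2| .$$
Integrate along the translates of this segment by at most $\delta$, and average. By (4.8) and (4.10),
$$h(t,0)\le h_*+C\delta^{1/2}+C\delta^{-1}T^{-\beta/2}\le h_*+C\delta^{1/2}.$$

*Step 4: lower bound.* Put
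$$d=t-\tau,\qquad k=-\frac y{\kappa d},\qquad g=h-h_*+\frac{y^2}{2\kappa d},\qquad g_-=\max(-g,0).$$
Then $g_y=v-k$ and $g_\tau=\frac\kappa2k^2-F$. We have $g\ge0$ at $\tau=s$. By (4.9), $g_-$ is bounded and vanishes for $|y|\ge1$. Since $v_\tau+F_y=0$, $k_\tau=k/d$ and $k_y=-1/(\kappa d)$,
$$W_\tau+J_y\le C\varepsilon\mu+\frac1d\Big((v-k)^2+\frac2\kappa F-v^2\Big).$$

We test this inequality with $\varphi=(d-\delta)_+\,g_-$. This function is Lipschitz and vanishes on $\partial\Omega$. The corresponding functional $\int\varphi W\,dy$ again pairs an antiderivative with an entropy. We obtain
$$\iint_{\varphi>0}\Big((d-\delta)(g_\tau W+g_yJ)+g_-W\Big)\le C\varepsilon+\iint\frac\varphi d\Big((v-k)^2+\frac2\kappa F-v^2\Big).$$
Here $\varphi/d\le g_-$ and $W=(v-k)^2+w-v^2$, so the terms $(v-k)^2$ can be dropped from both sides. Using (3.6), (4.10), (4.11) and (4.5), we find
$$\iint_{\varphi>0}(d-\delta)\,g_y^4\le C\varepsilon+C\Gamma^2\delta^{-6}T^{-\beta/2}\le C\delta^4 .$$

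Hence there is a time $\tau$ with $2\delta\le d\le3\delta$ and $\int_{g<0}g_y^4\,dy\le C\delta^2$. At this time $g_-\le C\delta^{1/2}$, and so
$$h(\tau,y)\ge h_*-C\delta^{1/3}\qquad\text{for }|y|\le\delta^{2/3}.$$
On this interval the mean of $h(\tau)-h(t)$ is at most $C\delta^{1/3}$ by (4.10). The oscillation of $h(t)$ is at most $C\delta^{1/3}$ by (4.8). Therefore $h(t,0)\ge h_*-C\delta^{1/3}$, which proves (4.7). ∎

### 4.4. Proof of the decay estimate

We return to the unscaled variables. Let $T_i=4^i$ for $i\ge i_0$, with $i_0$ large. When $i$ is fixed we write $T=T_i$. By Lemma 4.4 there is $t_i\in[T,2T]$ with
$$\int_{|y|\ge D/4}v(t_i)^2\,dy\le CT^{-\beta}\mathcal E. \tag{4.12}$$
Put $G_i(\tau)=S_{\tau-t_i}h(t_i)$. For $\tau\le16T$, (4.3) shows that $G_i$ does not change on $y\ge D$ if $h(t_i)$ is replaced by its constant continuation to the left of $D/4$. The same argument applies on $y\le-D$. Hence
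$$\int_{|y|\ge D}(\partial_yG_i(\tau))^2\,dy\le CT^{-\beta}\mathcal E. \tag{4.13}$$

The difference $\Delta=h(t_{i+1})-G_i(t_{i+1})$ has compact support. Integrating $h_\tau$ and $\partial_\tau G_i$ gives $\|\Delta\|_1\le CT\mathcal E$, and we also have $\|\Delta_y\|_2^2\le C\mathcal E$. On $|y|\le D$, Lemma 4.5 improves the first bound by the factor $T^{-\sigma_1}$. On $|y|\ge D$, (4.13) and (4.12) for the index $i+1$ improve the second bound by the factor $T^{-\beta}$. Lemma 4.3(i) and the Cauchy–Schwarz inequality on these two regions give
$$\|h(t_{i+1})-G_i(t_{i+1})\|_*\le CT_i^{-\sigma_1/3}\,\Theta(T_i)^{2/3}. \tag{4.14}$$

Next we compare energies. Let $3T\le t'<t''\le16T$. Apply Lemma 4.5 at both times, with $s=t_i$. This yields
$$\Big|\int_{t'}^{t''}\!\!\int_{-D}^D\big(F-\tfrac\kappa2(\partial_yG_i)^2\big)\Big|\le CT^{1-\sigma_1}\mathcal E .$$
By (2.4), (4.4), (4.13) and Lemma 4.4, the bound remains true with $\frac\kappa2v^2$ in place of $F$ and $\mathbb R$ in place of $[-D,D]$.

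Mark the quantities belonging to the reflected solution by a check. Since $4e=v_+^2+v_-^2+O(r^3)$, we conclude that
$$4\int_{t'}^{t''}E\,d\tau=\int_{t'}^{t''}\Big(\|\partial_yG_i\|_2^2+\|\partial_y\check G_i\|_2^2\Big)d\tau+O(T^{1-\sigma_1}\mathcal E). \tag{4.15}$$

Define
$$M_i=1+\max_{i_0\le l\le i}\big(\|h(t_l)\|_*+\|\check h(\check t_l)\|_*\big).$$
Take $t'=3T$ and $t''=4T$ in (4.15). Lemma 4.3(ii), (iii) and the monotonicity of $E$ give
$$T_{i+1}^{1/2}E(T_{i+1})\le CM_i^{3/2}+CT_i^{-\sigma_1}\Theta(T_i).$$
For $i_0$ large it follows that
$$\Theta(T_{i+2})\le\max\big\{\Theta(T_{i+1}),\ CM_i^{3/2}+\tfrac12\Theta(T_i)\big\}.$$
By induction, $\Theta(T_i)\le CM_i^{3/2}$. Now (4.14) and Lemma 4.3(ii) imply
$$M_{i+1}\le\big(1+CT_i^{-\sigma_1/3}\big)M_i .$$
The product of these factors converges, and $M_{i_0}\le C$ because $\|h\|_*\le\|v\|_{L^1}$. Thus $M_i$ and $\Theta$ are bounded. This means that $E(t)\le Ct^{-1/2}$, which proves (4.1).

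### 4.5. Identification of the profile

We now know that $\mathcal E\le CT^{-1/2}$. Summing (4.14) with the help of Lemma 4.3(ii) gives
$$\|G_i(\tau)-G_l(\tau)\|_*\le CT_l^{-\sigma_1/3}\qquad\text{for }i\ge l,\ \tau\ge t_i. \tag{4.16}$$
The difference has compact support, so the same bound holds in $L^\infty$. Since $S_\tau$ preserves minima, $\min h(t_l)=-P+O(T_l^{-\sigma_1/3})$ for some number $P$.

Set $Q=P+\int v(0)\,dy$. The limits of $h$ at $\mp\infty$ are $0$ and $Q-P$, so $0\le P,Q\le C$. Write $N=N_{P,Q}$ and $\Phi=\int_{-\infty}^yN$. Explicitly,
$$\Phi(\tau,y)+P=\begin{cases}\min\{y^2/(2\kappa\tau),\,P\},&y\le0,\\ \min\{y^2/(2\kappa\tau),\,Q\},&y\ge0.\end{cases}$$

Let $T=T_i$ be large, $\tau\in[3T,16T]$ and $\sigma_2=\sigma_1/12$. Choose $l$ with $T_l$ comparable to $T^{1/4}$. The function $h(t_l)$ is bounded by $C$ and is constant on each side of an interval $|y|\le CT^{1/4}$. Minimize in the Hopf–Lax formula separately over this interval and over the two half-lines. This shows that $G_l=\Phi$ for $|y|\ge C_1\sqrt T$, with a suitable constant $C_1$, and that $|G_l-\Phi|\le CT^{-\sigma_2}$ everywhere. By (4.16),
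$$\|G_i(\tau)-\Phi(\tau)\|_\infty\le CT^{-\sigma_2}. \tag{4.17}$$

We pass to the derivatives. Take $C_2$ sufficiently larger than $C_1$. Both $G_i$ and $\Phi$ are bounded, with second derivatives at most $C/T$. On $|y|\le C_2\sqrt T$ their first derivatives therefore have supremum and total variation $O(T^{-1/2})$. On this interval we integrate by parts and use (4.17). On the two remaining half-lines we use Lemma 4.3(iii) and (4.16), recalling that $G_l$ is constant on each half-line $\pm y\ge C_1\sqrt T$. The result is
$$\|\partial_yG_i(\tau)-N(\tau)\|_2^2\le CT^{-1/2-\sigma_2}.$$

Let $t\in[4T,16T]$. Use (4.15) with $t''=t$ and $t'=t-T^{1-\sigma_2/2}$. Since $E$ is nonincreasing,
$$4E(t)\le\|N(t)\|_2^2+\|\check N(t)\|_2^2+Ct^{-1/2-\sigma_2/2}. \tag{4.18}$$
On $[-D,D]$, Lemmas 4.5 and 4.3(i) bound the mean and the oscillation of $h(t)-G_i(t)$ by $CT^{-\sigma_1/3}$. This interval contains the support of $N(t)$, and the total variation of $N(t)$ is $O(t^{-1/2})$. Integration by parts and (4.17) give
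$$\Big|\int(v-N)N\,dy\Big|\le Ct^{-1/2-\sigma_2}. \tag{4.19}$$
The same holds for the reflected solution.

Finally put $(P_+,Q_+)=(P,Q)$ and $(P_-,Q_-)=(\check Q,\check P)$. Use $V=(v_+,v_-)$ as affine coordinates for the state, and let $\tilde V$ have the components $N_{P_\pm,Q_\pm}(t,x\mp\theta t)$. Then $|\tilde V|\le Ct^{-1/2}$, and
$$e(\tilde V)=\tfrac14|\tilde V|^2+O(|\tilde V|^3),\qquad \nabla e(\tilde V)=\tfrac12\tilde V+O(|\tilde V|^2).$$
The function $e$ is convex on the bounded set $K$ and uniformly convex near $\bar U$. For large $t$, the energy relative to $\tilde V$ therefore satisfies
$$\begin{aligned}C^{-1}\|V-\tilde V\|_2^2&\le\int\big(e(V)-e(\tilde V)-\nabla e(\tilde V)\cdot(V-\tilde V)\big)dx\\ &\le E(t)-\tfrac14\|\tilde V\|_2^2-\tfrac12\int\tilde V\cdot(V-\tilde V)\,dx+Ct^{-1}.\end{aligned}$$
By (4.18) and (4.19), the right side is at most $Ct^{-1/2-\sigma_2/2}$. This proves (4.2) with $\sigma=\sigma_2/4$ for large $t$. Increasing $C$ covers all $t\ge1$ and completes the proof of Theorem 4.1. ∎
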